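# An upper-symbol approach to the virial expansion of Coulomb matter

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a neutral quantum gas of point electrons and nuclei with Coulomb interaction, in the thermodynamic limit at a fixed positive temperature. We prove Ebeling's low-density expansion of the free energy with remainder $o(\rho^2)$. This identifies the two terms that follow the Debye–Hückel correction: the logarithmic term of order $\rho^2\log\rho$, and the second virial term, which contains the bound states, scattering and exchange of two particles. The masses are arbitrary, the Coulomb potential is not regularized, and no charge symmetry is assumed. The proof carries over Liang's combination of upper symbols, relative entropy and the Golden–Thompson inequality from the free Bose gas to an interacting reference state. This reduces the long-range part of the problem to a classical Gaussian integral.

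## 1. Introduction

We consider finitely many species of nonrelativistic particles, with masses $m_a$ and charges $e_a$, described by the Hamiltonian
$$
H=\sum_i\frac{-\Delta_i}{2m_i}+\sum_{i<j}\frac{e_ie_j}{|x_i-x_j|}. \tag{1.1}
$$
If the negative particles are fermions, the system is stable [DL]. Its free energy per unit volume $f$ then exists at every inverse temperature $\beta$ and every neutral family of densities $\rho_a$ [LL]. Our aim is to expand $f$ when the total density $\rho$ is small.

The Coulomb potential is not integrable, and the usual virial coefficients diverge. Debye and Hückel [DH] argued that it is screened at distances of order $\kappa^{-1}$, where $\kappa^2=4\pi\beta\sum_a\rho_ae_a^2$. Abe [Ab] found a logarithmic correction for the classical electron gas. Ebeling [Eb] computed the quantum second virial coefficient. The resulting prediction is
$$
\boxed{\ \beta f=\beta f_{\rm ideal}-\frac{\kappa^3}{12\pi}-\frac{\pi\beta^3}{3}\Big(\sum_a\rho_ae_a^3\Big)^2\big(\log(3\kappa)+\gamma_{\rm E}\big)-\frac12\sum_{a,b}\rho_a\rho_bB_{ab}+o(\rho^2).\ } \tag{1.2}
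$$
Here $f_{\rm ideal}$ is the Boltzmann free energy, $\gamma_{\rm E}$ is Euler's constant, and $B_{ab}$ is a renormalized trace of the two-body Coulomb semigroup.

Formula (1.2) has been rederived and extended by resummation of path-integral diagrams [AP] and by effective field theory [BY]. It serves as a benchmark for simulations of hydrogen [RLER]. These derivations are formal; see [BM, Chapters I, V and VI].

On the rigorous side, Lebowitz and Peña [LP] identified the ideal-gas term. Fefferman [Fe], Conlon, Lieb and Yau [CLY], and Graf and Schenker [GS] derived ideal mixtures of atoms and molecules when the temperature vanishes together with the density. For classical systems, screening was proved by Brydges and Federbush [BF2] and Imbrie [Im], and the Debye–Hückel limit under charge symmetry by Kennedy [Ke]. The classical planar one-component plasma was recently treated by Boursier and Leblé [BL]. The closest quantum result is Fontaine's [Fo], which obtains Debye–Hückel theory in a combined classical and mean-field limit, assuming charge symmetry and Boltzmann statistics. To our knowledge, neither the logarithmic term nor the coefficient $B_{ab}$ has been established for (1.1).

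We prove (1.2) for every fixed $\beta$. Two features of (1.1) obstruct the classical methods. Stability depends on the Pauli principle, so it is lost on taking absolute values in the path integral. Moreover, quantum correlations are expected to decay only algebraically [BM, Chapter IV], whereas the classical expansions yield exponential decay.

We avoid the second obstruction with an idea of Liang [Li1, Li2], developed for the derivation of nonlinear Gibbs measures from Bose gases. There, the Golden–Thompson inequality bounds the partition function by a classical expectation for the point process of the free state. A matching trial state comes from reweighting the upper symbol of that state, and a Berezin–Lieb inequality controls its entropy.

Our reference state contains fermions and the full Coulomb singularity, so coherent states are not available. However, every state $\Gamma$ has a positive upper symbol with respect to the vectors $\Gamma^{1/2}(\cdot,X)$. We show that the resulting two bounds agree to order $\rho^2$. Only a time-independent electrostatic field remains, and this field is screened.

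Several other ingredients have earlier sources.

- The first obstruction is handled by complex interpolation in the coupling constant, following an idea of Brydges and Federbush [BF1].
- The trial state is an instance of Petz's recovery map [Pe].
- The use of finite-range covariances comes from renormalization theory [BGM].
- Large fields are controlled by optimizing over Gaussian shifts, in the spirit of [BG].
- The passage from periodic to Dirichlet states goes back to [Ro].

### 1.1. Organization of the paper

Section 2 states Theorem 2.3 and deduces it from a comparison of pressures, Theorem 2.6. Section 3 introduces the objects used in that comparison. Section 4 proves the two variational bounds. Sections 5 and 6 analyze the reference state and the Gaussian integral. Section 7 gives a priori bounds for the trial state, and Section 8 completes the proof. The appendices contain the stability, covariance and two-body estimates.

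## 2. Setup and results

### 2.1. Many-body framework

We set $\hbar=1$ and count different spin states as different species.

**Assumption 2.1.** There are $s$ species, with masses $m_a>0$. Their charges $e_a$ are nonzero integer multiples of a common unit, and both signs occur. Each species is bosonic ($\varsigma_a=1$) or fermionic ($\varsigma_a=-1$). All negative species are fermionic.

Let $H_{\mathbf N,L}$ be (1.1) with Dirichlet conditions in a cube of side $L$, for particle numbers $\mathbf N=(N_a)$ and the prescribed statistics. A vector $\boldsymbol\rho=(\rho_a)\in[0,\infty)^s$ is *neutral* if $\sum_ae_a\rho_a=0$.

We use the following theorem of Lieb and Lebowitz [LL]. Along neutral $\mathbf N$ with $\mathbf N/L^3\to\boldsymbol\rho$, the limit
$$
f(\boldsymbol\rho)=-\lim_{L\to\infty}\frac1{\beta L^3}\log\operatorname{Tr}e^{-\beta H_{\mathbf N,L}}
$$
exists and is convex in $\boldsymbol\rho$. For sufficiently negative chemical potentials,
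$$
p(\boldsymbol\mu):=\lim_{L\to\infty}\frac1{\beta L^3}\log\sum_{\mathbf N}e^{\beta\boldsymbol\mu\cdot\mathbf N}\operatorname{Tr}e^{-\beta H_{\mathbf N,L}}=\sup_{\boldsymbol\rho\ \rm neutral}\big(\boldsymbol\mu\cdot\boldsymbol\rho-f(\boldsymbol\rho)\big), \tag{2.1}
$$
where the sum includes non-neutral $\mathbf N$. We write
$$
\rho=\sum_a\rho_a,\quad \chi=\beta\sum_a\rho_ae_a^2,\quad \kappa^2=4\pi\chi,\quad g_{ab}=\beta e_ae_b,\quad \lambda_a=(2\pi\beta/m_a)^{1/2}.
$$

### 2.2. Two-body coefficients

Let $m_{ab}^{-1}=m_a^{-1}+m_b^{-1}$. For a potential $w$, put $h^w_{ab}=-\Delta/(2m_{ab})+e_ae_bw$ on $L^2(\mathbb R^3)$ and
$$
G^w_{ab}(x)=\Big(\frac{2\pi\beta}{m_{ab}}\Big)^{3/2}\Big[e^{-\beta h^w_{ab}}(x,x)+\delta_{ab}\,\varsigma_a\,e^{-\beta h^w_{ab}}(x,-x)\Big].
$$
We write $G_{ab}$ when $w=|x|^{-1}$, and define
$$
B_{ab}=\lim_{r\to\infty}\Big[\int_{|x|<r}\Big(G_{ab}(x)-1+\frac{g_{ab}}{|x|}-\frac{g_{ab}^2}{2|x|^2}\Big)dx+\frac{2\pi}3g_{ab}^3\log r\Big]. \tag{2.2}
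$$
The two terms of $G_{ab}$ give a splitting $B_{ab}=B^{\rm d}_{ab}+\delta_{ab}\varsigma_aB^{\rm x}_a$. Up to normalization, these are Ebeling's direct and exchange virial functions in the form used in [AP].

We also need an approximation of $B_{ab}$. Fix a smooth, radial, nonincreasing probability density $\varphi$ supported in $\{|x|\le1/2\}$. Set
$$
\eta=\varphi*\varphi,\qquad \eta_r=r^{-3}\eta(\cdot/r),\qquad V_r=|x|^{-1}*\eta_r .
$$
Then $0\le V_r\le|x|^{-1}$, and $V_r=|x|^{-1}$ for $|x|\ge r$. With $\widehat w(k)=\int w(x)e^{-ik\cdot x}dx$, we have $0\le\widehat\eta_r\le1$ and $\widehat V_r=4\pi\widehat\eta_r/k^2$.

For $R\ge1$, let $v=|x|^{-1}-V_R$. Define $B^R_{ab}$ by (2.2) with $G_{ab}$ replaced by $e^{-g_{ab}V_R}G^v_{ab}$. The following lemma is proved in Appendix C.

**Lemma 2.2.** *Both limits exist. With $C_0$ independent of $R$,*
$$
\Big|B^R_{ab}-B_{ab}+\frac{\pi\beta g_{ab}}{3m_{ab}}\Big|\le\frac{C_0}R .
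$$

### 2.3. The virial expansion

Put
$$
F(\boldsymbol\rho)=\sum_a\rho_a\big(\log(\rho_a\lambda_a^3)-1\big)-\frac{\kappa^3}{12\pi}-\frac12\sum_{a,b}\rho_a\rho_b\Big[B_{ab}+\frac{2\pi}3g_{ab}^3\big(\log(3\kappa)+\gamma_{\rm E}\big)\Big].
$$
Fix $c_*>0$. We call $\boldsymbol\rho$ *admissible* if it is neutral and $\rho_a\ge c_*\rho>0$ for all $a$.

**Theorem 2.3 (Virial expansion of Coulomb matter).** *Under Assumption 2.1, for every fixed $\beta>0$,*
$$
\beta f(\boldsymbol\rho)=F(\boldsymbol\rho)+o(\rho^2)\qquad(\rho\to0),
$$
*uniformly over admissible $\boldsymbol\rho$.*

Taking four species of density $n/2$ gives the following special case.

**Corollary 2.4 (Hydrogen).** *For unpolarized electrons and protons, each of density $n$, and $\kappa^2=8\pi\beta e^2n$,*
$$
\beta f=n\log\frac{n^2\lambda_{\rm e}^3\lambda_{\rm p}^3}{4}-2n-\frac{\kappa^3}{12\pi}-\frac{n^2}2\big(B^{\rm d}_{\rm ee}+2B^{\rm d}_{\rm ep}+B^{\rm d}_{\rm pp}\big)+\frac{n^2}4\big(B^{\rm x}_{\rm e}+B^{\rm x}_{\rm p}\big)+o(n^2).
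$$

**Remark 2.5.** For electrons and nuclei, the logarithmic term is present as soon as some nucleus has charge larger than $e$. We do not obtain a rate for the remainder, nor the terms of order $\rho^{5/2}$ predicted in [AP, BY].

### 2.4. A quantitative comparison

From now on $\beta=1$, which amounts to replacing $m_a,e_a$ by $m_a/\beta,\sqrt\beta e_a$. Constants $C,c$ and the symbols $O,o$ may depend on the species, on $c_*$ and on $R$. Constants $C_0,c_0$ do not depend on $R$. None of them depends on $\rho$ or $L$. The symbols $O_L,o_L$ refer to $L\to\infty$ at fixed $\boldsymbol\rho$.

Let $F_R$ be $F$ with $B^R_{ab}$ in place of $B_{ab}$.

**Theorem 2.6 (Comparison of pressures).** *Fix $R\ge1$. For admissible $\boldsymbol\rho$ with $\rho$ small, there is $\boldsymbol\mu=\boldsymbol\mu(\boldsymbol\rho)$ such that*
$$
\mu_a=\log(\rho_a\lambda_a^3)-\tfrac12e_a^2\kappa+O(\rho) \tag{2.3}
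$$
*and*
$$
-\frac{C_0}{R}\rho^2-o(\rho^2)\le p(\boldsymbol\mu)-\boldsymbol\mu\cdot\boldsymbol\rho+F_R(\boldsymbol\rho)\le o(\rho^2). \tag{2.4}
$$

*Proof of Theorem 2.3.* Neutrality gives $\sum_{a,b}\rho_a\rho_bg_{ab}/m_{ab}=0$. Hence $|F_R-F|\le C_0\rho^2/R$ by Lemma 2.2.

Fix $\delta>0$. For neutral $\boldsymbol\rho'$ with $|\boldsymbol\rho'-\boldsymbol\rho|\le\rho^{5/4}$, put
$$
A_{\boldsymbol\rho'}(\mathbf x)=F(\boldsymbol\rho')+\boldsymbol\mu(\boldsymbol\rho')\cdot(\mathbf x-\boldsymbol\rho').
$$
Apply Theorem 2.6 with $c_*/2$, taking $R$ large and then $\rho$ small. By (2.1),
$$
f\ge A_{\boldsymbol\rho'}-\delta\rho^2\ \text{ on all neutral densities},\qquad f(\mathbf x')\le A_{\boldsymbol\rho'}(\mathbf x')+\delta\rho^2\ \text{ for some neutral }\mathbf x'. \tag{2.5}
$$
The first inequality gives $f(\boldsymbol\rho)\ge F(\boldsymbol\rho)-\delta\rho^2$.

In this neighborhood, the Hessian of $F$ lies between $c_0/\rho$ and $C_0/\rho$. Also $\boldsymbol\mu=\nabla F+O(\rho|\log\rho|)$ by (2.3). Let $r=K_0\sqrt\delta\,\rho^{3/2}$, with $K_0$ to be chosen.

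We claim that $|\mathbf x'-\boldsymbol\rho'|<r$ whenever $|\boldsymbol\rho'-\boldsymbol\rho|\le r$. Otherwise, let $\boldsymbol\rho''$ be the point of the segment $[\boldsymbol\rho',\mathbf x']$ at distance $r$ from $\boldsymbol\rho'$. The affine function $A_{\boldsymbol\rho''}-A_{\boldsymbol\rho'}$ increases along the segment and is at least $c_0r^2/(4\rho)$ at $\boldsymbol\rho''$. By (2.5), it is at most $2\delta\rho^2$ at $\mathbf x'$. This is impossible if $c_0K_0^2>8$.

Let $\mathbf w$ be a subgradient of $f$ at $\boldsymbol\rho$ in the neutral hyperplane. Choose a unit vector $\mathbf u$ in this hyperplane such that the projection of $\mathbf w-\nabla F(\boldsymbol\rho)$ is a nonnegative multiple of $\mathbf u$. For $\boldsymbol\rho'=\boldsymbol\rho+r\mathbf u$, the claim gives $\mathbf u\cdot(\mathbf x'-\boldsymbol\rho)\ge0$. Therefore
$$
f(\boldsymbol\rho)\le f(\mathbf x')-\mathbf w\cdot(\mathbf x'-\boldsymbol\rho)\le A_{\boldsymbol\rho'}(\mathbf x')-\nabla F(\boldsymbol\rho)\cdot(\mathbf x'-\boldsymbol\rho)+\delta\rho^2\le F(\boldsymbol\rho)+C_0\delta\rho^2.
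$$
Since $\delta$ is arbitrary, the theorem follows. ∎

## 3. Proof strategy

Fix $R$, and set
$$
\ell=\rho^{-5/8},\qquad\sigma=\rho^{2/5}.
$$
Thus $\rho^2\ell^3=\rho^{1/8}$, $\sigma\rho/\ell=\rho^{2+1/40}$ and $\sigma\rho\le\ell^{-2}\le\rho$.

### 3.1. The long-range potential

We replace $V_R$ by a potential $W$ whose screened version $\mathsf C$ has finite range. The construction is in Appendix B.

**Lemma 3.1.** *There are a radial Schwartz function $W$, a smooth radial function $\mathsf C$ supported in $\{|x|\le4\ell\}$, and a function $\zeta$ with $\sigma\widehat\eta_\ell\le\zeta\le\sigma\widehat\eta_\ell+C\rho^2$, such that*
$$
\widehat W=\frac{(1-\zeta)\widehat V_R}{1+\chi\zeta\widehat V_R},\qquad \widehat{\mathsf C}=\frac{\widehat W}{1+\chi\widehat W}, \tag{3.1}
$$
$$
\mathsf C(x)=V_R(x)-\kappa+O(\rho)\quad(|x|\le R),\qquad \mathsf C(x)=\frac{e^{-\kappa|x|}}{|x|}+O(\rho)\quad(|x|\ge R). \tag{3.2}
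$$

It follows that $0\le\widehat{\mathsf C}\le\widehat W\le\widehat V_R$, that $\widehat{\mathsf C}\le\chi^{-1}$, and that $|\mathsf C(x)|\le C/(1+|x|)$. Moreover,
$$
\widehat W(k)^{-1}\ge c(k^2+\sigma\rho)\ \text{ for all }k,\qquad \widehat W(k)^{-1}\le C(k^2+\sigma\rho)\ \text{ for }|k|\le\kappa, \tag{3.3}
$$
$$
\int\chi\zeta\widehat V_R\,dk\le C(\sigma\rho/\ell+\rho^3)=o(\rho^2). \tag{3.4}
$$
We choose
$$
\mu_a=\log(\rho_a\lambda_a^3)+\tfrac12e_a^2\big(\mathsf C(0)-V_R(0)\big),\qquad z_a=\rho_ae^{e_a^2\mathsf C(0)/2}\le C_0\rho .
$$
Then (2.3) follows from (3.2).

### 3.2. The reference state

We work on the torus $\mathbb T=(\mathbb R/L\mathbb Z)^3$, with all potentials periodized. On its Fock space, let $\mathcal T$ be the kinetic energy, let $\mathcal N=\sum_a\mathcal N_a$ be the particle number, and put
$$
\mathcal V=\sum_{i<j}e_ie_jv(x_i-x_j),\qquad \mathbb H=\mathcal T+\mathcal V-\sum_a\mu^L_a\mathcal N_a,\qquad \Gamma=\frac{e^{-\mathbb H}}{\operatorname{Tr}e^{-\mathbb H}} .
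$$
Here $\mu_a^L$ is defined by $e^{\mu_a^L}e^{\Delta/2m_a}(x,x)=z_a$. Thus $\mu^L_a=\mu_a+\frac12e_a^2V_R(0)+O(e^{-L})$. Appendix A proves
$$
\mathcal T+t\mathcal V\ge\tfrac12\mathcal T-C\mathcal N,\qquad 0\le t\le2. \tag{3.5}
$$
For small $\rho$, both $\operatorname{Tr}e^{-\mathbb H}$ and $\operatorname{Tr}e^{-\mathbb H-\mathcal V}$ are therefore at most $e^{CL^3}$.

A configuration $X$ is a finite family of positions, each carrying a species. Its size is $|X|$, and its charge distribution is $q_X=\sum_ie_i\delta_{x_i}$. We write
$$
q(u)=\int u\,dq,\qquad D_w(q,q')=\iint w(x-y)\,dq(x)\,dq'(y),\qquad D_w(q)=D_w(q,q).
$$

Define a positive measure on pairs $\omega=(X,Y)$ by
$$
d\mathcal Z(X,Y)=\big|e^{-\mathbb H/2}(X,Y)\big|^2\,dX\,dY .
$$
Here we sum over particle sectors and then forget the labels in $X$ and in $Y$. Kernels include the projection onto the prescribed statistics. The measure $\mathcal Z$ is symmetric in $X$ and $Y$, and its $X$-marginal is the diagonal of $e^{-\mathbb H}$.

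For a bounded, possibly complex, external charge density $J$, put
$$
Z(J)=\int e^{-\frac12D_W(q_X+J)}\,d\mathcal Z .
$$
For real $J$, let $\langle\cdot\rangle_J$ denote expectation for the probability measure $Z(J)^{-1}e^{-\frac12D_W(q_X+J)}d\mathcal Z$.

The proof of Theorem 2.6 has three steps.

**Step 1: Compare with $Z$.** The Golden–Thompson inequality bounds the pressure in terms of $Z(0)$. The upper symbol of $\Gamma$ gives a trial state in which the particle positions are distributed as $Y$ under $\langle\cdot\rangle_J$.

**Step 2: Compute $Z$.** We write $Z(J)$ as a Gaussian integral with covariance $\mathsf C$. On blocks of side $\ell$, its interaction is small.

**Step 3: Estimate the trial energy.** We choose a constant $J$ that makes the state neutral on average. Replacing $X$ by $Y$, and $W$ by $V_R$, then costs at most $C_0\rho^2/R+o(\rho^2)$ per unit volume.

## 4. Entropy inequalities

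Let $\mathsf S$ be the von Neumann entropy, and let $\mathcal H,\mathcal H_{\rm cl}$ be the quantum and classical relative entropies. We use the following Berezin–Lieb inequality [Li2, Lemma B.1]. If $X\mapsto\psi_X$ is a continuous family of unit vectors indexed by a separable metric space, and $\mathbb P,\mathbb P'$ are probability measures, then
$$
\mathcal H\Big(\int|\psi_X\rangle\langle\psi_X|\,d\mathbb P',\ \int|\psi_X\rangle\langle\psi_X|\,d\mathbb P\Big)\le\mathcal H_{\rm cl}(\mathbb P',\mathbb P). \tag{4.1}
$$

**Proposition 4.1.** *We have*
$$
p(\boldsymbol\mu)\le\liminf_{L\to\infty}L^{-3}\log Z(0). \tag{4.2}
$$
*For every real constant $J$, there is a translation-invariant state $\widetilde\Gamma_J$ whose position distribution is the law of $Y$ under $\langle\cdot\rangle_J$, and*
$$
\operatorname{Tr}(\mathbb H\widetilde\Gamma_J)-\mathsf S(\widetilde\Gamma_J)\le-\log Z(J)-\tfrac12\big\langle D_W(q_X+J)\big\rangle_J. \tag{4.3}
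$$

*Proof.* Since $\widehat V_R\ge\widehat W$, the Coulomb energy in $\mathbb R^3$ is at least
$$
\mathcal V+\tfrac12D_W(q_X)-\tfrac12V_R(0)\sum_ie_i^2 .
$$
Consider $O_L(L^3)$ particles in a cube of side $L'=L-\sqrt L$, embedded in $\mathbb T$. Periodizing $v$ changes nothing. Periodizing $W$ changes the energy by $o_L(1)$, because $W$ is a Schwartz function. The min–max principle and the Golden–Thompson inequality give
$$
e^{\boldsymbol\mu\cdot\mathbf N}\operatorname{Tr}e^{-H_{\mathbf N,L'}}\le e^{o_L(1)}\operatorname{Tr}e^{-\mathbb H-\frac12D_W(q)}\le e^{o_L(1)}Z(0).
$$
Together with (2.1), this proves (4.2).

The kernel of $\Gamma^{1/2}$ is continuous, since $\mathcal V$ is in the Kato class in each sector. For labelled configurations with $\Gamma(X,X)>0$, put $\psi_X=\Gamma^{1/2}(\cdot,X)/\Gamma(X,X)^{1/2}$. Then
$$
\Gamma=\int|\psi_X\rangle\langle\psi_X|\,d\mathbb P(X),\qquad d\mathbb P=\Gamma(X,X)\,dX .
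$$
Let $\mathbb P'$ be the probability measure proportional to $e^{-\frac12D_W(q_X+J)}\mathbb P$, and set
$$
\widetilde\Gamma_J=\int|\psi_X\rangle\langle\psi_X|\,d\mathbb P'(X)=Z(J)^{-1}\,e^{-\mathbb H/2}\,e^{-\frac12D_W(q+J)}\,e^{-\mathbb H/2}.
$$
Its diagonal is the stated law. It is bounded by a multiple of $\Gamma$, so its energy and entropy are finite. Writing out both sides of (4.1) and cancelling $\log\operatorname{Tr}e^{-\mathbb H}$ gives (4.3). ∎

## 5. Cluster representation of the reference state

Finite complex measures on pairs $\omega=(X,Y)$ form a commutative Banach algebra. Its norm is the total variation, and its product $*$ is the image of the product measure under union of configurations. A subscript $n$ denotes the part with $|X|=|Y|=n$. We write $\operatorname{diam}\omega$ for the diameter of $X\cup Y$.

**Proposition 5.1.** *For small $\rho$, we have $\mathcal Z=\exp_*\nu$, where $\nu=\sum_{n\ge1}\nu_n$ is translation invariant and*
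$$
\int(1+\operatorname{diam}\omega)\,d|\nu_n|\le(C\rho)^nL^3. \tag{5.1}
$$
*In particular, $\nu_1=\mathcal Z_1$ and $\nu_2=\mathcal Z_2-\frac12\mathcal Z_1*\mathcal Z_1$. Under $\nu$, the configurations $X$ and $Y$ contain equally many particles of each species.*

*Proof.* Divide $\mathbb T$ into equal closed cubic cells of side between $R$ and $2R$. For a set $P$ of cells, let $\mathcal Z(P)$ be defined like $\mathcal Z$, with Dirichlet conditions on the interior of their union. Put
$$
w(P)=\sum_{P'\subset P}(-1)^{|P\setminus P'|}\mathcal Z(P').
$$
If $P$ and $P'$ do not touch, then $\mathcal Z(P\cup P')=\mathcal Z(P)*\mathcal Z(P')$, because $v$ has range $R$. The same then holds for $w$. Thus $\mathcal Z=\sum_Pw(P)$ is the partition function of a gas of connected, mutually non-touching sets of cells. Also $w_0(P)=0$ for $P\ne\varnothing$.

To estimate $w_n(P)$, replace $\mathcal V$ by $t\mathcal V$ with $t\in\mathbb C$. For a test function $|\Phi|\le1$, the Feynman–Kac formula gives
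$$
\int\Phi\,dw_n^t(P)=\sum_{|\mathbf N|=n}\frac{e^{\boldsymbol\mu^L\cdot\mathbf N}}{\mathbf N!}\sum_\pi\pm\int dX\int\prod_id\mathbb B_{x_i,x_{\pi(i)}}(\gamma_i)\,\mathbf 1_P(\gamma)\,e^{-t\int_0^1\mathcal V(\gamma)}\,\Phi\big(\gamma(0),\gamma(\tfrac12)\big).
$$
Here $\pi$ preserves species, $\mathbb B$ is the unnormalized bridge measure, and $\mathbf 1_P$ requires the paths to meet exactly the cells of $P$. This expression is entire in $t$ and bounded on $0\le\operatorname{Re}t\le2$.

*The line $\operatorname{Re}t=0$.* Let $\#\gamma$ be the number of cells met by a path. It has all exponential moments. Hence, for each $A$, the kernel $\int e^{A\#\gamma}d\mathbb B_{x,y}$ and its integral over $y$ are bounded by a constant $C_A$.

Use $\mathbf 1_P\le e^{-A|P|}\prod_ie^{A\#\gamma_i}$, keeping the starting points in the cells of $P$. After enlarging $C_A$, a cycle of length $k$ contributes at most $C_A^k|P|$. The generating function of the sum over permutations is therefore at most
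$$
\exp\Big(s|P|\sum_{k\ge1}\frac{(yC_A)^k}k\Big)\le e^{|P|}
$$
for a small fugacity $y=y(A)$. Hence $\|w_n^t(P)\|\le(C_A\rho)^ne^{(1-A)|P|}$.

*The line $\operatorname{Re}t=2$.* In each sector, $\mathcal Z^t(P')$ has density $e^{\boldsymbol\mu^L\cdot\mathbf N}k(X,Y)k(Y,X)$, where $k$ is the kernel of $e^{-(\mathcal T+t\mathcal V)/2}$ with Dirichlet conditions. In the Trotter formula, the imaginary part of $t\mathcal V$ contributes unitary factors. Hölder's inequality for Schatten norms and (3.5) give
$$
\|k\|_{L^2}^2\le\operatorname{Tr}e^{-\mathcal T-2\mathcal V}\le C^n\operatorname{Tr}e^{-\mathcal T/2}\le C^ne^{|P|}.
$$
The last step is the same cycle estimate. Summing over $P'\subset P$, we get $\|w^t_n(P)\|\le(C\rho)^ne^{2|P|}$.

The three-lines theorem now yields
$$
\|w_n(P)\|\le(C_A\rho)^ne^{-(A-3)|P|/2}.
$$
For a large fixed $A$, the weights $e^{|P|}\sum_n(2C_A\rho)^{-n}\|w_n(P)\|$ satisfy the Kotecký–Preiss condition [KP]. The absolute cluster series with these weights is at most $CL^3$.

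Let $\nu$ be the cluster series with the weights $w(P)$ and the product $*$. It converges absolutely, and $\exp_*\nu=\mathcal Z$. A cluster $P_1,\dots,P_k$ has diameter at most $C\sum_i|P_i|$, which gives (5.1). Finally, $\nu_n$ is a polynomial in $\mathcal Z_1,\dots,\mathcal Z_n$, and the remaining assertions follow. ∎

For later use, $\nu_1=\sum_az_a\,p_a(x-y)\,dx\,dy$, where $p_a$ is an even probability density. Up to $O(e^{-L})$ in $L^1$, it is the kernel of $e^{\Delta/8m_a}$.

## 6. Estimates of the Gaussian integral

Let $\phi$ be the smooth real Gaussian field on $\mathbb T$ with covariance $\mathsf C$, and let $\mathbb E$ be its expectation. Put ${:}e^{ie\phi}{:}=e^{e^2\mathsf C(0)/2}e^{ie\phi}$ and ${:}\phi^2{:}=\phi^2-\mathsf C(0)$.

Divide $\mathbb T$ into $M\le L^3/\ell^3$ equal blocks $\square$ of side between $\ell$ and $2\ell$. Let $\square^+$ be the union of $\square$ and its 26 neighbors. Choose a smooth partition of unity $\vartheta_\square\ge0$, supported in $\square^+$, with $|\nabla\vartheta_\square|\le C/\ell$. Define
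$$
U_\square=\int\vartheta_\square\Big[\sum_a\rho_a\big({:}e^{ie_a\phi}{:}-1\big)+\frac\chi2{:}\phi^2{:}+iJ\phi\Big]dx,\qquad U=\sum_\square U_\square .
$$
By neutrality and the definition of $\chi$, only Wick powers of order at least three occur when $J=0$.

For a complex measure $\mathfrak b$ on nonempty configurations, put
$$
\mathfrak b[\phi]=\int e^{iq_X(\phi)}d\mathfrak b,\qquad \|\mathfrak b\|_*=\max_\square\int_{X\cap\square\neq\varnothing}e^{2|X|}\,d|\mathfrak b|,\qquad I(J,\mathfrak b)=\mathbb E\,e^{U+\mathfrak b[\phi]} .
$$
If $\mathfrak b$ is translation invariant, then
$$
\|\mathfrak b\|_*\le C\ell^3L^{-3}\int|X|\,e^{2|X|}\,d|\mathfrak b|. \tag{6.1}
$$
Let $\mathfrak b_0$ be the $X$-marginal of $\nu-\nu_1$. By (5.1), $\|\mathfrak b_0\|_*\le C\rho^{1/8}$.

We now apply the sine-Gordon transformation. Write $e^{-\frac12D_W(q_X+J)}$ as the expectation of $e^{i(q_X+J)(\phi)}$ for the field with covariance $W$. The function $e^{iq_X(\phi)}$ is multiplicative under union, so its $\mathcal Z$-integral is $\exp\int e^{iq_X(\phi)}d\nu$. By (3.1), the weight $e^{-\frac\chi2\int\phi^2}$ changes the covariance from $W$ to $\mathsf C$. We obtain
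$$
Z(J)=Z_{\rm G}\,I(J,\mathfrak b_0),\qquad \log Z_{\rm G}=L^3\Big(\rho+\frac\chi2\mathsf C(0)\Big)-\frac12\sum_k\log\big(1+\chi\widehat W(k)\big), \tag{6.2}
$$
where $k$ runs over $(2\pi/L)\mathbb Z^3$.

### 6.1. A product bound

Set $\epsilon_0=\rho^{1/20}$ and $J_0=(\rho/\ell^3)^{1/2}$.

**Lemma 6.1.** *Let $\epsilon_0\le\epsilon\le1$ and $\|J\|_\infty\le\epsilon J_0$. Put*
$$
\mathcal G_\square=\big(1+|U_\square|/\epsilon\big)^3e^{(\operatorname{Re}U_\square)_+}.
$$
*Then $\mathbb E\prod_{\square\in\mathcal X}\mathcal G_\square\le C^{|\mathcal X|}$ for every set $\mathcal X$ of blocks.*

*Proof.* **Step 1: Reduction to one block.** Let $\|h\|_{\mathsf C}$ be the Cameron–Martin norm. Talagrand's inequality [Ta, FU] states that any law with finite relative entropy $\mathcal H_{\rm cl}$ with respect to the law of $\phi$ can be realized as $\phi+h$, with $\frac12\mathbb E\|h\|_{\mathsf C}^2\le\mathcal H_{\rm cl}$. With the Gibbs variational principle, this gives
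$$
\log\mathbb E\,e^{\Phi(\phi)}\le\mathbb E\sup_h\Big[\Phi(\phi+h)-\frac12\|h\|^2_{\mathsf C}\Big]
$$
for continuous $\Phi\ge0$.

Define $\Psi(t)=\sum_a\rho_a(e^{ie_at}-1)+\chi t^2/2$. Then $\operatorname{Re}\Psi\ge0$, and
$$
|\Psi^{(k)}(t)|\le C\rho\,|t|^{2-k}\min(1,|t|),\qquad k=0,1,2. \tag{6.3}
$$
For a small fixed $c_1>0$, put
$$
E_\square(h)=\int_{\square^+}\Big[c_1\big(|\nabla h|^2+\sigma\rho h^2\big)+\sum_a\rho_a(1-\cos e_ah)\Big].
$$
Since $\widehat{\mathsf C}^{-1}=\chi+\widehat W^{-1}$, (3.3) implies
$$
\frac12\|h\|^2_{\mathsf C}\ge\sum_{\square\in\mathcal X}\Big[\int\vartheta_\square\operatorname{Re}\Psi(h)+\frac{E_\square(h)}{27}\Big].
$$
It is therefore enough to prove, for one block,
$$
\mathbb E\sup_h\Big[\log\mathcal G_\square(\phi+h)-\int\vartheta\operatorname{Re}\Psi(h)-\frac E{27}\Big]\le C. \tag{6.4}
$$
Here $\vartheta=\vartheta_\square$ and $E=E_\square(h)$. All spatial norms below are taken on $\square^+$.

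With $\xi_a={:}e^{ie_a\phi}{:}-1-ie_a\phi$, we have the identity
$$
U_\square(\phi+h)=U_\square(\phi)+\int\vartheta\Psi(h)+T_1+T_2+T_3, \tag{6.5}
$$
$$
T_1=\sum_a\rho_a\int\vartheta\,\xi_a(e^{ie_ah}-1),\qquad T_2=\int\vartheta\,\phi\,\Psi'(h),\qquad T_3=i\int\vartheta Jh .
$$

**Step 2: The random coefficients.** For a stationary field $\xi$, let $\psi=(\ell^{-2}-\Delta)^{-1}\xi$ and $[\xi]=|\nabla\psi|+|\psi|/\ell$. Integration by parts gives
$$
\Big|\int\vartheta\,\xi\,u\Big|\le C\int_{\square^+}[\xi]\,\big(|\nabla u|+|u|/\ell\big). \tag{6.6}
$$
If the covariance of $\xi$ is supported in $\{|y|\le4\ell\}$, then
$$
\mathbb E[\xi]^2\le C\int|y|^{-1}\,\big|\mathbb E\,\xi(y)\overline{\xi(0)}\big|\,dy.
$$
The covariance of $\xi_a$ is $O(\mathsf C^2)$. By (3.2),
$$
\mathbb E[\xi_a]^2\le C|\log\rho|,\qquad\mathbb E[\phi]^2\le C\rho^{-1/2}.
$$
Using $\widehat{\mathsf C}\le\chi^{-1}$, we also have
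$$
\mathbb E\Big|\int\vartheta\phi\Big|^2\le\frac{C\ell^3}\rho,\qquad \mathbb E|U_\square|^2\le C\rho^2\ell^3\int|\mathsf C|^3+\frac{C\ell^3}\rho\|J\|_\infty^2\le C\epsilon^2 .
$$
Define
$$
\Theta_1=1+\frac1\epsilon\Big(|U_\square(\phi)|+\rho\sum_a\|[\xi_a]\|_2\Big),\qquad \Theta_2=1+\frac{\rho^{1/4}}\ell\|[\phi]\|_3+J_0\Big|\int\vartheta\phi\Big| .
$$
Then $\mathbb E\Theta_1^2\le C$. Every moment of $\Theta_2$ is bounded, because the fields entering it are Gaussian.

**Step 3: Arbitrary shifts.** Since $\ell^{-2}\le\rho$, (6.6) gives
$$
|T_1|\le C\epsilon\,\Theta_1\sqrt E. \tag{6.7}
$$
In $T_2$, subtract from $\Psi'(h)$ its mean over $\square^+$. Then (6.6) and the Poincaré inequality in $L^{3/2}$ give the first of the bounds
$$
|T_2|\le C\Theta_2\Big(\rho^{-1/4}\ell\,\|\nabla\Psi'(h)\|_{3/2}+(\rho\ell^3)^{-1/2}\|\Psi'(h)\|_1\Big),\qquad |T_3|\le C\epsilon\sqrt\rho\,\|h\|_2. \tag{6.8}
$$
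We have $\rho\|h\|_2^2\le CE/\sigma$ and $\rho^{3/4}\ell^{3/2}=\rho^{-3/16}\le\sigma^{-1/2}$. Hence (6.3) and Hölder's inequality yield
$$
|T_2|+|T_3|\le C\Theta_2\sqrt{E/\sigma},\qquad\Big|\int\vartheta\Psi(h)\Big|\le CE/\sigma. \tag{6.9}
$$

**Step 4: Shifts of small energy.** Let $E_*=c_2\sigma\rho\ell^3=c_2\rho^{-19/40}$, and suppose $E\le E_*$. If $c_2$ is small, the mean $\bar h$ of $h$ over $\square^+$ satisfies $|e_1\bar h|\le1/2$. Distinguishing whether $|e_1h|\le1$ or not, we find
$$
h^2\le C(1-\cos e_1h)+C|h-\bar h|^6 .
$$
The Sobolev inequality and $\rho E_*^2\le1$ give
$$
\rho\|h\|_2^2\le CE+C\rho E^3\le CE,\qquad\|h\|_6^2\le CE .
$$
Consequently, $\|\nabla\Psi'(h)\|_{3/2}\le C\rho\|h\|_6\|\nabla h\|_2\le C\rho E$ and $\|\Psi'(h)\|_1\le CE$. Using (6.8) and $\|h\|_3^2\le\|h\|_2\|h\|_6$, we get
$$
|T_2|\le C\rho^{1/8}\Theta_2E,\qquad|T_3|\le C\epsilon\sqrt E,\qquad\Big|\int\vartheta\Psi(h)\Big|\le C\rho^{1/4}E^{3/2}. \tag{6.10}
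$$

**Step 5: Conclusion.** Note that $\sigma E_*=c_2\rho^{-3/40}$. Suppose first that $\Theta_2\le c\rho^{-3/80}$ with $c$ small. Using (6.10) for $E\le E_*$ and (6.9) for $E>E_*$, we obtain $|T_2|+|T_3|\le E/108+C$.

If instead $\Theta_2>c\rho^{-3/80}$, then $\sigma^{-1}\le C\Theta_2^{11}$, and (6.9) gives $|T_2|+|T_3|\le E/108+C\Theta_2^{13}$. In both cases, (6.5) and (6.7) imply
$$
\big(\operatorname{Re}U_\square(\phi+h)\big)_+\le\int\vartheta\operatorname{Re}\Psi(h)+\frac E{54}+C\big(\Theta_1^2+\Theta_2^{13}\big).
$$
Since $\rho^{1/8}\le\epsilon$ and $\sigma^{-1}\le\epsilon E_*$, the same estimates give
$$
|U_\square(\phi+h)|\le C\epsilon\,(\Theta_1+\Theta_2)(1+E)^2 .
$$
Thus $3\log(1+|U_\square(\phi+h)|/\epsilon)\le E/54+C(\Theta_1+\Theta_2)$. Adding the two bounds and taking expectations proves (6.4). ∎

### 6.2. The expansion

**Proposition 6.2.** *There is $\epsilon_1>0$, independent of $\rho$ and $L$, with the following properties.*

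1. *On the set $\|J\|_\infty<\epsilon_1J_0$, $\|\mathfrak b\|_*<\epsilon_1$, the function $I$ has an analytic logarithm with $|\log I|\le CM$.*
2. *If $\|J\|_\infty\le\epsilon_0J_0$, then for every measure $\mathfrak o$,*
$$
\Big|\frac{\mathbb E\big[\mathfrak o[\phi]\,e^{U+\mathfrak b_0[\phi]}\big]}{I(J,\mathfrak b_0)}-\mathbb E\,\mathfrak o[\phi]\Big|\le C\epsilon_0M\|\mathfrak o\|_* .
$$
3. *For $J=0$, we have $\log I(0,\mathfrak b_0)=\frac12\mathbb EU^2+\mathbb E\,\mathfrak b_0[\phi]+O(\epsilon_0^3M)$.*

*Proof.* Let $\epsilon_0\le\epsilon\le1$, $\|J\|_\infty\le\epsilon J_0$ and $\|\mathfrak b\|_*\le\epsilon$. Split $\mathfrak b=\sum_{\mathcal X}\mathfrak b_{\mathcal X}$ according to the set $\mathcal X$ of blocks occupied by the configuration. Then $e^{U+\mathfrak b[\phi]}=\prod_i(1+f_i)$, with two kinds of factors:

- $f_i=e^{U_\square}-1$, with support $\mathcal X_i=\{\square\}$ and $\tau_i=C\epsilon$;
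- $f_i=e^{\mathfrak b_{\mathcal X}[\phi]}-1$, with support $\mathcal X_i=\mathcal X$ and $\tau_i=2\|\mathfrak b_{\mathcal X}\|$.

Since $|e^{U_\square}-1|\le\epsilon\mathcal G_\square$, Lemma 6.1 gives, for every set $P$ of indices,
$$
\mathbb E\prod_{i\in P}|f_i|\le\prod_{i\in P}\tau_i,\qquad \max_\square\sum_{i:\,\square\in\mathcal X_i}\tau_ie^{2|\mathcal X_i|}\le C\epsilon .
$$

Write $i\sim i'$ if the two supports are within distance $12\ell$. As $\mathsf C$ has range $4\ell$, the expectation $\mathbb E\prod_{i\in P}f_i$ factorizes over the connected components of $P$. Hence $I$ is a polymer partition function.

For small $\epsilon$, we have $\sum_{i'\sim i}\tau_{i'}e^{2|\mathcal X_{i'}|}\le|\mathcal X_i|$. Induction on the depth of a spanning tree rooted at $i$ then gives
$$
\sum_{P\ni i\ \rm connected}\ \prod_{i'\in P}\tau_{i'}e^{|\mathcal X_{i'}|}\le\tau_ie^{2|\mathcal X_i|}.
$$
So the Kotecký–Preiss condition holds with the size function $\sum_{i\in P}|\mathcal X_i|$. This proves (1).

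Now take $\epsilon=\epsilon_0$ and $\mathfrak b=\mathfrak b_0$. The same argument shows that
$$
\mathcal L(t,t')=\log\mathbb E\prod_i(1+tf_i)\prod_{\mathcal X}\big(1+t'\mathfrak o_{\mathcal X}[\phi]\big)
$$
is analytic and bounded by $CM$ for $|t|<c/\epsilon_0$ and $|t'|<c/\|\mathfrak o\|_*$. The difference in (2) is $\partial_{t'}\mathcal L(1,0)-\partial_{t'}\mathcal L(0,0)$, so Cauchy's estimates prove (2). They also give
$$
\mathcal L(1,0)=\sum_i\mathbb Ef_i+\frac12\sum_{i\ne i',\ i\sim i'}\big(\mathbb Ef_if_{i'}-\mathbb Ef_i\,\mathbb Ef_{i'}\big)-\frac12\sum_i(\mathbb Ef_i)^2+O(\epsilon_0^3M).
$$
Because $\|\mathfrak b_0\|_*\le\epsilon_0^2$, the terms containing a factor of the second kind sum to $\mathbb E\,\mathfrak b_0[\phi]+O(\epsilon_0^3M)$. For the first kind, Taylor's formula, Lemma 6.1 and $\mathbb EU_\square=0$ give
$$
\mathbb Ef_\square=\tfrac12\mathbb EU_\square^2+O(\epsilon_0^3),\qquad\mathbb Ef_\square f_{\square'}=\mathbb EU_\square U_{\square'}+O(\epsilon_0^3)\quad(\square\ne\square').
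$$
Summing proves (3). ∎

### 6.3. The partition function

**Proposition 6.3.** *We have $L^{-3}\log Z(0)=\boldsymbol\mu\cdot\boldsymbol\rho-F_R(\boldsymbol\rho)+o(\rho^2)+o_L(1)$.*

*Proof.* We use (6.2) and Proposition 6.2(3). The remainder per unit volume is $O(\epsilon_0^3\ell^{-3})=O(\rho^{2+1/40})$. Three terms remain.

*The determinant.* By (3.1), $1+\chi\widehat W=(1+\chi\widehat V_R)/(1+\chi\zeta\widehat V_R)$. So (3.4) allows us to replace $\widehat W$ by $\widehat V_R$. Put $\Lambda(t)=t-\log(1+t)$. Then
$$
\frac12\int\Lambda\Big(\frac{\kappa^2}{k^2}\Big)\frac{dk}{(2\pi)^3}=\frac{\kappa^3}{12\pi}.
$$
Since $0\le\Lambda'(t)\le t$, the function $\chi^{-2}[\Lambda(\kappa^2/k^2)-\Lambda(\chi\widehat V_R)]$ is dominated by its limit $\frac12[(4\pi/k^2)^2-\widehat V_R^2]$, which is integrable. Dominated convergence and Plancherel's theorem give
$$
\lim_{L\to\infty}\frac{\log Z_{\rm G}}{L^3}=\rho+\frac\chi2\big(\mathsf C(0)-V_R(0)\big)+\frac{\kappa^3}{12\pi}-\frac{\chi^2}4\int\big(|x|^{-2}-V_R^2\big)dx+o(\rho^2). \tag{6.11}
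$$

*The variance.* With $\Phi(t)=e^{-t}-1+t-t^2/2$, Wick's theorem gives
$$
L^{-3}\,\mathbb EU^2=\sum_{a,b}\rho_a\rho_b\int\Phi(g_{ab}\mathsf C)\,dx .
$$
By (3.2), we may replace $\mathsf C$ by $V_R$ on $|x|\le R$ and by $e^{-\kappa|x|}/|x|$ outside. The error in the integral is $O(\kappa+\rho\ell)=o(1)$. On $|x|>R$, dominated convergence applies to $\Phi(t)+t^3/6$, while
$$
\int_{|x|>R}\frac{e^{-3\kappa|x|}}{|x|^3}dx=-4\pi\big(\log(3\kappa R)+\gamma_{\rm E}\big)+o(1).
$$
Therefore
$$
\int\Phi(g_{ab}\mathsf C)=\lim_{r\to\infty}\Big[\int_{|x|<r}\Phi(g_{ab}V_R)+\frac{2\pi}3g_{ab}^3\big(\log(3\kappa r)+\gamma_{\rm E}\big)\Big]+o(1). \tag{6.12}
$$

*The clusters.* Those with $n\ge3$ contribute $O(\rho^3)$ per unit volume. Separating the center of mass shows that the $X$-marginal of $\nu_2$ is
$$
\frac12\sum_{a,b}z_az_b\big(G^v_{ab}(x_1-x_2)-1\big)\,dx_1\,dx_2,
$$
up to an error exponentially small in $L$. The function $G^v_{ab}-1$ is integrable, and $\mathsf C\to V_R$ uniformly. Since $\mathbb Ee^{iq(\phi)}=e^{-\frac12D_{\mathsf C}(q)}$,
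$$
L^{-3}\,\mathbb E\,\mathfrak b_0[\phi]=\frac12\sum_{a,b}\rho_a\rho_b\int(G^v_{ab}-1)\,e^{-g_{ab}V_R}\,dx+o(\rho^2)+o_L(1). \tag{6.13}
$$

Now use $\chi^2=\sum_{a,b}\rho_a\rho_bg_{ab}^2$. The integrands multiplying $\frac12\rho_a\rho_b$ in (6.11)–(6.13) add up to
$$
e^{-g_{ab}V_R}G^v_{ab}-1+g_{ab}V_R-\frac{g_{ab}^2}{2|x|^2}.
$$
As $\sum_{a,b}\rho_a\rho_bg_{ab}=0$, we may replace the term $g_{ab}V_R$ by $g_{ab}/|x|$. The definitions of $B^R_{ab}$ and $\boldsymbol\mu$ give the result. ∎

Together with (4.2), this proves the upper bound in (2.4).

## 7. A priori bounds for the trial state

**Lemma 7.1 (Neutrality).** *There is a real constant $J_*$ with $|J_*|\le C\sigma J_0$ such that*
$$
\langle q_X(1)\rangle_{J_*}=0,\qquad|\log Z(J_*)-\log Z(0)|\le C\sigma M=o(\rho^2)L^3.
$$

*Proof.* For constant $J$,
$$
\partial_J\log Z=-\widehat W(0)\big(\langle q_X(1)\rangle_J+JL^3\big).
$$
Proposition 6.2(1) and Cauchy's estimate bound this by $CM/J_0$ for $|J|\le\epsilon_1J_0/2$. By (3.3),
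$$
\big|L^{-3}\langle q_X(1)\rangle_J+J\big|\le C\sigma J_0 .
$$
The intermediate value theorem gives $J_*$, and the derivative bound gives the last assertion. ∎

From now on, $\langle\cdot\rangle=\langle\cdot\rangle_{J_*}$ and $\widetilde\Gamma=\widetilde\Gamma_{J_*}$. Define
$$
S_X(k)=L^{-3}\big\langle|q_X(e^{ik\cdot x})|^2\big\rangle,
$$
and similarly $S_Y$. Then $\langle D_w(q_X)\rangle=\sum_k\widehat w(k)S_X(k)$.

**Lemma 7.2 (Fluctuations).** *We have $\langle|Y|\rangle\le C\rho L^3$. For fixed $r$, the expected number of pairs in $Y$ at distance at most $r$ is $O_L(L^3)$. For all $k$, we have $S_X(k)+S_Y(k)\le C\rho^{1/8}$. For $|k|\le\kappa$,*
$$
S_X(k)+S_Y(k)\le C\,\widehat W(k)^{-1}\le C(k^2+\sigma\rho).
$$

*Proof.* Let $A(\omega)$ be real and additive under union, with $|A|\le C|X|$. Then $e^{tA}\mathcal Z=\exp_*(e^{tA}\nu)$. Hence
$$
\langle e^{tA}\rangle=\frac{I(J_*,\mathfrak b_0+\mathfrak a_t)}{I(J_*,\mathfrak b_0)},
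$$
where $\mathfrak a_t$ is the $X$-marginal of $(e^{tA}-1)\nu$. For $|t|\le1$, (5.1) gives $\|\mathfrak a_t\|_*\le C|t|\rho\ell^3$. Cauchy's estimates on the disc $|t|\le c/(\rho\ell^3)$ yield
$$
|\langle A\rangle|\le C\rho L^3,\qquad\operatorname{Var}A\le C\rho^2\ell^3L^3=C\rho^{1/8}L^3. \tag{7.1}
$$
All Fourier modes of $q_X$ and $q_Y$ have mean zero, by translation invariance and Lemma 7.1. This gives the first and third assertions. The second follows by applying (7.1) to the Fourier modes in
$$
\sum_{i,j}\eta_{r'}(y_i-y_j)=L^{-3}\sum_k\widehat\eta_{r'}(k)\Big|\sum_ie^{ik\cdot y_i}\Big|^2,
$$
with $r'$ so large that $\eta_{r'}>0$ on $\{|x|\le r\}$.

Let $|k|\le\kappa$, and let $u$ be $\cos(k\cdot x)$ or $\sin(k\cdot x)$. Then
$$
\partial_t^2\log Z(J_*+tu)\big|_{t=0}=\widehat W(k)^2\operatorname{Var}q_X(u)-\widehat W(k)\|u\|_2^2 .
$$
The left side is at most $CM/J_0^2\le CL^3/\rho$. Since $\rho^{-1}\le C\widehat W(k)$ by (3.3), we get $S_X(k)\le C/\widehat W(k)$.

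Finally, take $A=q_Y(u)-q_X(u)$ and $|t|\le1$. Because $p_a$ is even, the one-particle part of $\mathfrak a_t$ has density $O(\rho k^2)=O(\rho^2)$. Thus $\|\mathfrak a_t\|_*\le C\rho^2\ell^3$. By Proposition 6.2(1), $\log I$ is Lipschitz near $\mathfrak b_0$ with constant $CM$. Therefore $|\log\langle e^{tA}\rangle|\le C\rho^2L^3$, and so $\operatorname{Var}A\le C\rho^2L^3$. The bound on $S_Y$ follows. ∎

We next compare the energies of $X$ and $Y$. Put $\ell'=\rho^{-3/4}$ and $K=V_R-V_{\ell'}$. This potential is supported in $\{|x|\le\ell'\}$ and satisfies
$$
\|\nabla K\|_1\le C\ell',\qquad\|\Delta K\|_1\le8\pi,\qquad\|\nabla K\|_2\le C_0R^{-1/2}.
$$

**Proposition 7.3.** *With $\mathcal D=D_K(q_Y)-D_K(q_X)$,*
$$
L^{-3}\big|\langle\mathcal D\rangle\big|\le C_0\rho^2/R+o(\rho^2)+o_L(1).
$$

*Proof.* Put $q^\pm_\omega=q_Y\pm q_X$, so that $\mathcal D=D_K(q^-_\omega,q^+_\omega)$. Both $q^\pm_\omega$ are additive under union. Expanding $\exp_*\nu$ therefore gives
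$$
\mathcal D\,\mathcal Z=(\mathcal D\nu+\nu')*\mathcal Z,
$$
where $\nu'$ is the image under union of $D_K(q^-_\omega,q^+_{\omega'})\,d\nu(\omega)\,d\nu(\omega')$. Let $\mathfrak o$ be the $X$-marginal of $\mathcal D\nu+\nu'$. As in (6.2),
$$
\langle\mathcal D\rangle=\frac{\mathbb E\big[\mathfrak o[\phi]\,e^{U+\mathfrak b_0[\phi]}\big]}{I(J_*,\mathfrak b_0)} .
$$
Since $\mathcal D=0$ for one particle, $\mathfrak o=\mathfrak o_2+\mathfrak o_{\ge3}$. Here $\mathfrak o_2$ is the $X$-marginal of $\mathcal D\mathcal Z_2$.

Pairing particles of equal species in $X$ and $Y$ gives
$$
\|K*q^-_\omega\|_1\le C|X|\operatorname{diam}\omega\,\|\nabla K\|_1.
$$
Thus the average of $|D_K(q^-_\omega,q^+_{\omega'})|$ over translations of $\omega'$ is at most $CL^{-3}|X||X'|\,\ell'\operatorname{diam}\omega$. Together with $|\mathcal D|\le C|X|^2$, (5.1) and (6.1), this yields
$$
\|\mathfrak o_{\ge3}\|_*\le C\rho^3\ell'\ell^3=o(\rho^2)\,\ell^3 .
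$$

Next write $\mathcal Z_2=\nu_2+\frac12\nu_1*\nu_1$. The contribution of $\nu_2$ to $\mathfrak o_2$ has total variation $O(\rho^2L^3)$. The other contribution has density bounded by
$$
C\rho^2\sum_{a,b}|p_a*p_b*K-K|(x_1-x_2).
$$
Since $\|(e^{t\Delta}-1)K\|_1\le8\pi t$, we get $\|\mathfrak o_2\|_*\le C\rho^2\ell^3$ for large $L$. Proposition 6.2(2) now shows that
$$
\langle\mathcal D\rangle=\mathbb E\,\mathfrak o_2[\phi]+o(\rho^2)L^3 .
$$

The symmetry of $\mathcal Z_2$ in $X$ and $Y$ gives
$$
\mathbb E\,\mathfrak o_2[\phi]=\frac12\int\big(D_K(q_Y)-D_K(q_X)\big)\Big(e^{-\frac12D_{\mathsf C}(q_X)}-e^{-\frac12D_{\mathsf C}(q_Y)}\Big)d\mathcal Z_2 .
$$
By (C.1), the two-particle heat kernel before symmetrization is at most $C_0$ times the free one. Passing to relative coordinates, we obtain
$$
\frac{|\mathbb E\,\mathfrak o_2[\phi]|}{L^3}\le C_0\rho^2\iint e^{-c_0|x-y|^2}|K(x)-K(y)|\,|\mathsf C(x)-\mathsf C(y)|\,dx\,dy\le C_0\rho^2\|\nabla K\|_2\|\nabla\mathsf C\|_2 .
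$$
Finally, $\|\nabla\mathsf C\|_2\le\|\nabla V_R\|_2\le C_0R^{-1/2}$, because $0\le\widehat{\mathsf C}\le\widehat V_R$. ∎

## 8. Coulomb energy of the trial state

*Proof of Theorem 2.6.* It remains to prove the lower bound in (2.4). By neutrality and $\widehat W(0)\ge0$, (4.3) gives
$$
\operatorname{Tr}(\mathbb H\widetilde\Gamma)-\mathsf S(\widetilde\Gamma)\le-\log Z(J_*)-\tfrac12\langle D_W(q_X)\rangle\le CL^3. \tag{8.1}
$$
The variational principle for $\mathbb H+\mathcal V$ then implies
$$
\operatorname{Tr}(\mathcal V\widetilde\Gamma)\ge-CL^3. \tag{8.2}
$$

**Step 1: Unfolding the torus.** Choose $\theta\in C_c^\infty((-1,L+1)^3)$ with
$$
\theta=1\ \text{on }[1,L-1]^3,\qquad|\nabla\theta|\le C,\qquad\sum_{n\in\mathbb Z^3}\theta(x+nL)^2=1 .
$$
Multiplication of periodic functions by $\theta$ is an isometry from $L^2(\mathbb T)$ into $L^2((-1,L+1)^3)$. Its second quantization maps $\widetilde\Gamma$ to a Dirichlet state $\Gamma'$ with the same entropy and particle numbers.

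The kinetic energy increases by at most $C\rho\int|\nabla\theta|^2=O(L^2)$. By translation invariance, the Coulomb energy of $\Gamma'$ equals the energy of $\widetilde\Gamma$ for the periodization of the pair potential $A_L(x)/|x|$, where
$$
A_L(x)=L^{-3}\int\theta(y)^2\,\theta(y+x)^2\,dy .
$$
We have $0\le A_L\le1$, $\widehat A_L\ge0$, $1-A_L(0)\le C/L$ and $|\nabla A_L|\le C/L$. Hence
$$
\frac{A_L(x)}{|x|}=A_L(0)\,v(x)+K(x)+A_L(x)V_{\ell'}(x)+O(L^{-1})\,\mathbf 1_{|x|\le\ell'} .
$$
The last term contributes $O_L(L^2)$ by Lemma 7.2. By (8.2), replacing $A_L(0)$ by $1$ costs $O(L^2)$ in an upper bound.

Let $w_L$ be the periodization of $A_LV_{\ell'}$. Since $A_L$ has support of diameter $O(L)$, we have $w_L\to V_{\ell'}$ pointwise. In particular, $K(0)+w_L(0)\to V_R(0)$, so the self-energies match the shift in $\mu^L_a$. We conclude that
$$
\operatorname{Tr}\Big[\Big(H-\sum_a\mu_a\mathcal N_a\Big)\Gamma'\Big]\le\operatorname{Tr}(\mathbb H\widetilde\Gamma)+\tfrac12\big\langle D_K(q_Y)+D_{w_L}(q_Y)\big\rangle+o_L(L^3).
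$$
The Gibbs variational principle, (2.1) and (8.1) give
$$
L^3p(\boldsymbol\mu)\ge\log Z(J_*)-\tfrac12\langle\mathcal D\rangle-\tfrac12\langle D_{K-W}(q_X)\rangle-\tfrac12\langle D_{w_L}(q_Y)\rangle-o_L(L^3). \tag{8.3}
$$

**Step 2: The change of potential.** In $\langle D_{K-W}(q_X)\rangle$, the mode $k=0$ contributes $O_L(1)$. For $k\neq0$ we use $\widehat K\le\widehat V_R$ and
$$
\widehat V_R-\widehat W=\widehat W\,\frac{\zeta(1+\chi\widehat V_R)}{1-\zeta}.
$$
For $|k|\le\kappa$, we have $\chi\widehat V_R\ge1/2$, and $\widehat WS_X\le C$ by Lemma 7.2. For $|k|>\kappa$, we have $\chi\widehat V_R\le1$ and $S_X\le C\rho^{1/8}$. There also $\zeta\le C\rho^2$, because $\kappa\ell\asymp\rho^{-1/8}$. Therefore
$$
\limsup_{L\to\infty}L^{-3}\langle D_{K-W}(q_X)\rangle\le C\int\big(\chi\zeta+\rho^{17/8}\big)\widehat V_R\,dk=o(\rho^2).
$$

**Step 3: The Coulomb tail.** The positive measures $L^{-3}\sum_k\widehat w_L(k)\delta_k$ have Fourier transforms $w_L$. By Lévy's continuity theorem, they converge weakly to $(2\pi)^{-3}\widehat V_{\ell'}\,dk$. Lemma 7.2 bounds $S_Y$ by a bounded function that is independent of $L$ and continuous off the sphere $|k|=\kappa$. Thus
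$$
\limsup_{L\to\infty}L^{-3}\langle D_{w_L}(q_Y)\rangle\le C\int\widehat V_{\ell'}\big(k^2+\sigma\rho+\mathbf 1_{|k|>\kappa}\big)dk\le C\Big(\frac1{\ell'^3}+\frac{\sigma\rho}{\ell'}\Big)=o(\rho^2).
$$

Insert Steps 2 and 3, Lemma 7.1, and Propositions 6.3 and 7.3 into (8.3). This gives
$$
p(\boldsymbol\mu)\ge\boldsymbol\mu\cdot\boldsymbol\rho-F_R(\boldsymbol\rho)-C_0\rho^2/R-o(\rho^2),
$$
and completes the proof. ∎

## Appendix A. Stability of the reference Hamiltonian

We prove (3.5). For charges $\pm1$ in $\mathbb R^3$, Baxter's inequality [Ba], [LS, Theorem 5.4] states that
$$
\sum_{i<j}\frac{e_ie_j}{|x_i-x_j|}\ge-3\sum_{i:\,e_i<0}\frac1{d(x_i)},
$$
where $d$ is the distance to the nearest positive charge.

The left side is affine in each charge. Let $\bar e=\max_a|e_a|$. When each $|e_i|$ varies in $[0,\bar e]$ with fixed sign, the minimum is attained at charges in $\{0,\pm\bar e\}$. So the inequality holds for our charges with $3\bar e^2$ in place of $3$.

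The function $\eta_R$ is radially nonincreasing. It is therefore an average, over a probability measure $\varpi(dr)$ on $(0,R]$, of uniform probability densities on balls of radius $r$. Let $\mathsf B_r$ be the ball of *diameter* $r$. Newton's theorem gives
$$
v(x)=\frac1{|x|}\int_{r>|x|}\Big(1-\frac{3|x|}{2r}+\frac{|x|^3}{2r^3}\Big)\varpi(dr)=\frac1{|x|}\int\frac{|\mathsf B_r\cap(\mathsf B_r+x)|}{|\mathsf B_r|}\,\varpi(dr).
$$
For $L>4R$, it follows that
$$
\mathcal V=\int\varpi(dr)\int_{\mathbb T}\frac{du}{|\mathsf B_r|}\sum_{\substack{i<j\\x_i,x_j\in\mathsf B_r+u}}\frac{e_ie_j}{|x_i-x_j|}\ge-3\bar e^2\sum_{i:\,e_i<0}\frac1{d(x_i)} .
$$
Now fix the positive particles. We have $d^{-1}\le1+d^{-1}\mathbf 1_{d<1}$ and $\int_{d<1}d^{-5/2}\le C\mathcal N$. On tori of side at least one, the Lieb–Thirring inequality bounds the sum of the negative eigenvalues of $-\Delta+1-u$ from below by $-C\int u_+^{5/2}$ (see [LS, Chapter 4]). Applying it to each negative species, with half of its kinetic energy, proves (3.5). ∎

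## Appendix B. Covariance estimates

*Proof of Lemma 3.1.* Let $Y_\kappa=e^{-\kappa|x|}/|x|$. Let $u$ be $Y_\kappa/4\pi$ times a smooth radial cutoff at scale $\ell$, equal to $1$ for $|x|\le\ell/2$ and $0$ for $|x|\ge\ell$. Since $\kappa\ell\asymp\rho^{-1/8}$, we have $(k^2+\kappa^2)\widehat u=1+O(\rho)$ uniformly in $k$. As $1-\widehat\eta_R\le Ck^2$, the real function
$$
Q=1-(k^2+\kappa^2\widehat\eta_R)\,\widehat u
$$
is also $O(\rho)$ uniformly. Define
$$
1-\zeta=(1-Q^2)(1-\sigma\widehat\eta_\ell),\qquad \widehat{\mathsf C}=4\pi\widehat\eta_R\,\widehat u\,(1+Q)(1-\sigma\widehat\eta_\ell)=\frac{4\pi\widehat\eta_R\,(1-\zeta)}{k^2+\kappa^2\widehat\eta_R}.
$$
The bounds on $\zeta$ are immediate. The product formula shows that $\mathsf C$ is smooth and supported in the ball of radius $3\ell+2R\le4\ell$. Since $\sup\chi\widehat{\mathsf C}<1$, the function $\widehat W=\widehat{\mathsf C}/(1-\chi\widehat{\mathsf C})$ is a Schwartz function, and it satisfies (3.1).

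Finally,
$$
\big|\widehat{\mathsf C}-\widehat\eta_R\widehat Y_\kappa\big|\le C\rho\,\widehat V_R+\sigma\chi^{-1}\widehat\eta_\ell .
$$
The integral of the right side is $O(\rho+\sigma\rho^{-1}\ell^{-3})=O(\rho)$. Hence $\mathsf C=\eta_R*Y_\kappa+O(\rho)$ uniformly.

For $|x|\le R$, insert $Y_\kappa=|x|^{-1}-\kappa+O(\kappa^2|x|)$. For $|x|\ge R$, the mean value property gives
$$
\eta_R*Y_\kappa=Y_\kappa\int\eta_R(y)\frac{\sinh\kappa|y|}{\kappa|y|}\,dy=(1+O(\rho))\,Y_\kappa .
$$
This proves (3.2). ∎

## Appendix C. Two-body estimates

Let $\gamma$ be a Brownian bridge on $[0,1]$ with generator $\Delta/2m_{ab}$ and arbitrary endpoints. Write $\mathbf E$ for its expectation. Conditionally on the path up to time $t'<t$, the mean of $|\gamma_t|^{-1}$ is at most $C_0\min(t-t',1-t)^{-1/2}$. Khasminskii's lemma therefore gives, for every $A$,
$$
\mathbf E\exp\Big(A\int_0^1|\gamma_t|^{-1}dt\Big)\le C_0(A), \tag{C.1}
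$$
uniformly in the endpoints. The same argument applies with the periodization of $v$ in place of $|x|^{-1}$.

*Proof of Lemma 2.2.* Write $g=g_{ab}$ and $m=m_{ab}$. By the Feynman–Kac formula and (C.1), $G^v_{ab}-1$ is bounded and has Gaussian decay. Since $V_R=|x|^{-1}$ for $|x|\ge R$, the limit $B^R_{ab}$ exists. It remains to show that $e^{-gV_R}G^v_{ab}-G_{ab}$ is integrable, and to compute its integral.

For the direct part, let $\gamma$ go from $0$ to $0$, and put
$$
P(x)=\int_0^1\frac{dt}{|x+\gamma_t|},\qquad\delta(x)=\int_0^1V_R(x+\gamma_t)\,dt-V_R(x).
$$
The direct part of the difference is $\mathbf E[e^{-gP}(e^{g\delta}-1)]$. We have $|\delta|\le C_0$, and
$$
\|\delta\|_{L^4(\mathbf E)}\le\frac{C_0}{(R+|x|)^2},\qquad\big\|e^{-gP}-e^{-g/(1+|x|)}\big\|_{L^2(\mathbf E)}\le\frac{C_0}{(1+|x|)^2}.
$$
The first bound follows from $|\nabla V_R(y)|\le C_0(R+|y|)^{-2}$. For the second, use the mean value theorem on the event $\sup_t|\gamma_t|\le|x|/2$, and (C.1) with the Gaussian tail of $\gamma$ on its complement. Consequently,
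$$
\mathbf E\big[e^{-gP}(e^{g\delta}-1)\big]=g\,\mathbf E\delta+\mathcal R,\qquad|\mathcal R|\le\frac{C_0|\mathbf E\delta|}{|x|}+\frac{C_0}{(1+|x|)^2(R+|x|)^2}.
$$
Since $-\Delta V_R=4\pi\eta_R$,
$$
\mathbf E\delta=-4\pi\int_0^1\int_0^{t(1-t)/2m}e^{\tau\Delta}\eta_R\,d\tau\,dt .
$$
Thus $\int\mathbf E\delta\,dx=-\pi/(3m)$ and $\int|\mathbf E\delta|\,|x|^{-1}dx\le C_0\|V_R\|_\infty\le C_0/R$. It follows that $\int|\mathcal R|\le C_0/R$.

For the exchange part, the bridge runs from $x$ to $-x$ and carries the weight $e^{-2m|x|^2}$. The corresponding $\delta$ is bounded by $\|V_R\|_\infty\le C_0/R$. By (C.1), this part contributes at most $C_0/R$. ∎
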